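\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}

\title[Inviscid limit to large BV solutions]{The inviscid limit of 1D barotropic Navier-Stokes equations to entropy solutions of large total variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\dd}{\mathsf d}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\subjclass[2020]{35Q35, 76N10, 35L65, 35L67}
\keywords{Inviscid limit, Large BV solution, Relative entropy, 1D barotropic Navier-Stokes system, Degenerate viscosity}

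\begin{abstract}
We study the inviscid limit of the one-dimensional barotropic Navier-Stokes system with pressure $\rho^\gamma$ and degenerate viscosity proportional to $\rho^\gamma$, for Euler data of arbitrarily large total variation. For the isothermal gas, $\gamma=1$, we prove that the solutions converge for all times to Nishida's entropy solution, and that the limit is H\"older stable under perturbations of the viscous data of any finite relative entropy. If $\gamma>1$ is close to $1$ in terms of the size of the data, we prove that inviscid limits exist and are global BV entropy solutions without vacuum. Nothing is assumed on the strength, the number or the interactions of the shocks. For these models, this removes the smallness assumption from the result of Chen-Kang-Vasseur \cite{CKV}. The proof rests on a weighted relative entropy in which every pressure level of a shock has its own shift.
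\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In the mass Lagrangian coordinates, a one-dimensional viscous barotropic gas with specific volume $v=1/\rho$ and velocity $u$ is governed by
\beq\label{NS}
\left\{\begin{array}{l}
v_t-u_x=0,\\[1mm]
u_t+p(v)_x=\eps\Big(\dfrac{\mu(v)}{v}u_x\Big)_x .
\end{array}\right.
\eeq
We take
\beq\label{laws}
p(v)=v^{-\gamma},\qquad \mu(v)=\gamma v^{-\gamma},\qquad \gamma\ge1 .
\eeq
Up to the normalizing factor $\gamma$, this is the degenerate viscosity $\rho^\alpha$ with $\alpha=\gamma$. For the isothermal gas it is $\mu=\rho$. We are interested in the limit $\eps\to0$, which formally leads to the Euler system
\beq\label{Euler}
v_t-u_x=0,\qquad u_t+p(v)_x=0 .
\eeq

For fixed $\eps$, large solutions with viscosity $\rho^\alpha$ were constructed by Mellet-Vasseur \cite{MV} for $\alpha<1/2$, by Haspot \cite{Haspot} for $1/2<\alpha\le1$, and by Constantin-Drivas-Nguyen-Pasqualotto \cite{CDNP} and Burtea-Haspot \cite{BH} for larger $\alpha\le\gamma$. Kang-Vasseur \cite{KV-global} obtained smooth solutions connecting two different far-fields, in order to supply solutions for their theory of shocks and inviscid limits.

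The system \eqref{Euler} also has a large data theory. For $\gamma=1$, Nishida \cite{Nishida} constructed global entropy solutions for all BV data away from vacuum. Colombo-Risebro \cite{CR} proved that they form a Lipschitz semigroup in $L^1$, and Cheng \cite{Cheng} proved their stability in a class of bounded entropy solutions with strong traces. Nishida-Smoller \cite{NiSm} extended the existence result to the case where $\gamma-1$ is small in terms of the total variation.

Much less is known on the passage from \eqref{NS} to \eqref{Euler}. The theorem of Bianchini-Bressan \cite{BB} concerns artificial viscosity and small total variation. For physical viscosity, isolated shocks were treated by Hoff-Liu \cite{HL} and, under a spectral condition, by Gu\`es-M\'etivier-Williams-Zumbrun \cite{GMWZ}. Chen-Perepelitsa \cite{CP} proved by compensated compactness that large solutions converge along a subsequence. That method gives neither BV regularity, nor absence of vacuum, nor uniqueness of the limit.

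Kang-Vasseur \cite{KV-contr,KV-unique} proved that a weak viscous shock is contractive, up to a weight and a shift, under arbitrary perturbations, and deduced its uniqueness among inviscid limits. We refer to \cite{EEKO} for the isothermal case, and to \cite{ZZ} for the long-time behavior. Chen-Kang-Vasseur \cite{CKV} then reached all entropy solutions of \emph{small} total variation. The shocks are weak in all of these works, and Blochas-Cheng \cite{BC} found that the contraction with a single shift can fail for large viscous shocks.

The purpose of this article is to justify the inviscid limit for the large solutions of Nishida and Nishida-Smoller.

\subsection{Main results}
We use the effective velocity $h:=u+\eps\,p(v)_x$ associated with the Bresch-Desjardins entropy \cite{BD,Haspot}. It transforms \eqref{NS}-\eqref{laws} into
\beq\label{NSh}
v_t-h_x=-\eps\,p(v)_{xx},\qquad h_t+p(v)_x=0 .
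\eeq
Let $e(v)=v^{1-\gamma}/(\gamma-1)$ if $\gamma>1$, and $e(v)=-\ln v$ if $\gamma=1$. The entropy of $U=(v,h)$ relative to $\hat U=(\hat v,\hat h)$ is
\[
\eta(U|\hat U):=\tfrac12(h-\hat h)^2+e(v)-e(\hat v)+p(\hat v)(v-\hat v).
\]
An entropy solution of \eqref{Euler} is a weak solution such that $(u^2/2+e(v))_t+(p(v)u)_x\le0$.

For $M\ge1$, let $\cB_M$ be the set of functions $U_0=(v_0,u_0)$ on $\bbr$ with $v_0>0$ and
\[
\|\ln v_0\|_{L^\infty}+\|u_0\|_{L^\infty}+TV(\ln v_0)+TV(u_0)\le M .
\]
Given $U_0\in\cB_M$ with limits $(v_\pm,u_\pm)$ at $\pm\infty$, we fix smooth monotone functions $\bar v,\bar u$ that equal $v_\pm,u_\pm$ for $\pm x\ge1$. We consider viscous data $(v_0^\eps,u_0^\eps)$, and assume
\beq\label{data}
U_0-(\bar v,\bar u)\in L^1(\bbr),\qquad (v_0^\eps-\bar v,\ u_0^\eps-\bar u)\in H^4(\bbr),\qquad \inf v_0^\eps>0 .
\eeq
Then \eqref{NS}-\eqref{laws} has a unique global smooth solution (see Appendix \ref{app}). We write $U^\eps=(v^\eps,h^\eps)$, and set
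\[
E_0:=\limsup_{\eps\to0}\int_\bbr\eta\big(U^\eps(0,x)\,|\,U_0(x)\big)\,dx .
\]
For $\gamma=1$, we denote by $\cS_tU_0$ the entropy solution of Nishida and Colombo-Risebro, recalled in Proposition \ref{prop:CR}.

\begin{theorem}\label{thm:main}
Let $\gamma=1$, and let $M\ge1$ and $T>0$ be arbitrary. There exists $C=C(M,T)$ such that, for any $U_0\in\cB_M$ and any data satisfying \eqref{data} and $E_0<\infty$,
\beq\label{main-est}
\limsup_{\eps\to0}\ \sup_{0\le t\le T}\int_\bbr\eta\big(U^\eps(t)\,|\,\cS_tU_0\big)\,dx\le C\big(E_0+\sqrt{E_0}\big).
\eeq
In particular, if $E_0=0$, the whole family $U^\eps$ converges to $\cS_tU_0$.
\end{theorem}

\begin{theorem}\label{thm:gamma}
For any $M\ge1$, there exists $\gamma_0>1$ such that the following holds for $1<\gamma\le\gamma_0$. Let $U_0\in\cB_M$, and assume \eqref{data} and $E_0=0$. Then every sequence $\eps\to0$ has a subsequence along which
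\[
\sup_{0\le t\le T}\int_{-R}^R\eta\big(U^\eps(t)\,|\,U^*(t)\big)\,dx\to0,\qquad\forall\, T,R>0,
\]
where $U^*$ is a global entropy solution of \eqref{Euler} with datum $U_0$. Moreover, $U^*(t)\in\cB_{M'}$ for all $t\ge0$, with $M'=M'(M,\gamma)$. Thus the limit has bounded variation and stays away from vacuum, uniformly in time.
\end{theorem}

\begin{remark}
Mollifying $U_0$ at the scale $\sqrt\eps$ gives data with $E_0=0$. In general, the data need not be bounded in $BV$ or $L^\infty$, nor bounded away from vacuum, uniformly in $\eps$. By Lemma \ref{lem:basic}, $u^\eps-h^\eps\to0$ in $L^2((0,T)\times\bbr)$. Hence the physical velocity has the same strong limit as $h^\eps$.
\end{remark}

\begin{remark}
The relation $\alpha=\gamma$ is used in Proposition \ref{prop:layer}, and we do not treat other viscosities. For $\gamma>1$ we do not prove that the limit is unique. The only missing ingredient for this is the analogue of Proposition \ref{prop:CR}, a statement on \eqref{Euler} alone. We also do not claim a uniform BV bound for $U^\eps$ itself.
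\end{remark}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:gamma}}

\subsection{Idea of Proof}
As in Chen-Krupa-Vasseur \cite{CKrV} and in \cite{CKV,Cheng}, we compare the solution, in a weighted relative entropy, with a front tracking approximation whose shocks are moved by the solution. The BV bound for the approximation does not depend on the order of the interactions, and the dissipation controls the errors in the shock speeds.

The new point is the treatment of a shock at the viscous level. Instead of translating a fixed profile, we move each pressure level $q$ of the shock by its own equation, \eqref{ode} below. (A space-dependent shift was used for multi-dimensional scalar laws in \cite{KVW}.) We take a weight of the form $1/(q-p_*)$, and add to the relative entropy a cost for deforming the profile. The time derivative of this cost cancels the viscous error exactly. What remains has a sign level by level, whatever the amplitude.

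The deformed layers may become wide, and this is dangerous at interactions. For a weak shock, the functional is concave in the weight, so that the layer can be made thin again at the price $O(\eps)$. For a strong shock, we keep the two tails of the layer rigid. The width is then bounded by the functional itself, and an interaction with a wave of strength $\delta$ multiplies the functional by only $1+O(|\delta|)$.

From now on we drop the superscript $\eps$, and write $p=p(v)$ and $V(q):=q^{-1/\gamma}$. Positive constants $C,c$ depend only on $M$ and $\gamma$, while $C_0$ may also depend on $T$, $U_0$ and $E_0$. We always take $\eps$ small.

\subsection{Basic estimates}
Let $\hat U=(\hat v,\hat h)$ be Lipschitz in $(t,x)$, and put
\[
P:=p(\hat v),\qquad \pi:=p-P,\qquad \psi:=h-\hat h .
\]
A direct computation from \eqref{NSh} gives
\beq\label{rel}
\partial_t\eta(U|\hat U)+\partial_x(\pi\psi)=\eps\pi p_{xx}-\pi\hat h_x-\psi(\hat h_t+P_x)+P_t(v-\hat v).
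\eeq
All our reference states will lie in a compact subset of $(0,\infty)\times\bbr$ depending only on $M$ and $\gamma$. For such states,
\beq\label{coer}
h^2+v+pv\le C\big(1+\eta(U|\hat U)\big),\qquad 1\le C\big(v+\eta(U|\hat U)\big).
\eeq

\begin{lemma}\label{lem:change}
Let $\hat U,\hat U'$ be reference states with pressures $P,P'$, and let $\eta=\eta(U|\hat U)$, $\eta'=\eta(U|\hat U')$. Then
\beq\label{change1}
\eta'\le\eta+C|\hat U-\hat U'|(1+\eta).
\eeq
If $a,a',\theta\in(0,C]$ satisfy $a'\le\theta a$ and $a'P'\le\theta aP$, then
\beq\label{change2}
a'\eta'\le\theta a\eta+C(1+\sqrt\eta).
\eeq
\end{lemma}
\begin{proof}
The first estimate follows from \eqref{coer} and
\[
\eta'-\eta=\eta(\hat U|\hat U')+(P'-P)(v-\hat v)+(\hat h-\hat h')\psi .
\]
For the second, we write
\[
a'\eta'-\theta a\eta=-(\theta a-a')\big(\tfrac12h^2+e(v)\big)-(\theta aP-a'P')v+O(1+|h|),
\]
and use $-e(v)\le\sqrt v$ together with \eqref{coer}.
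\end{proof}

Let $y(t,x)$ be the Eulerian position, defined by $y_x=v$, $y_t=u$, $y(0,0)=0$. We put $B(t,y_0):=\{x:|y(t,x)-y_0|\le1\}$.

\begin{lemma}\label{lem:basic}
We have
\beq\label{basic1}
\sup_{t\le T,\ y_0\in\bbr}\int_{B(t,y_0)}(1+h^2+v+pv)\,dx+\eps\int_0^T\!\!\int_\bbr p_x^2\,dxdt\le C_0,
\eeq
and
\beq\label{basic2}
\lim_{\eps\to0}\ \eps\int_0^T\|p(t)\|_{L^\infty}^2\,dt=0 .
\eeq
\end{lemma}
\begin{proof}
Take $\hat U=(\bar v(x),\bar u(y(t,x)))$ and $Z(t):=\int\eta(U|\hat U)dx$. Since $\int_{B(t,y_0)}v\,dx=2$, \eqref{coer} bounds the first integral in \eqref{basic1} by $C(1+Z)$. The same argument with $U_0$ in place of $\hat U$ gives $|B(0,0)|\le C_0$. Therefore $\|\hat U(0)-U_0\|_{L^1}\le C_0$, and $Z(0)\le C_0$ by \eqref{change1}. From \eqref{rel} and $u=h-\eps p_x$,
\begin{align*}
Z'+\eps\int p_x^2\,dx&=\int P_x(\eps p_x-\psi)\,dx-\int\bar u'(y)(\pi v+\psi u)\,dx\\
&\le\frac\eps2\int p_x^2\,dx+C_0(1+Z).
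\end{align*}
Gr\"onwall's lemma gives $Z\le C_0$ and \eqref{basic1}.

Since $\eta\to\infty$ as $v\to0$, the measure of $\{x:p>b\}$ tends to zero as $b\to\infty$, uniformly in $t$ and $\eps$. For large $b$,
\beq\label{sup-p}
\|p\|_{L^\infty}^2\le2b^2+2\,|\{p>b\}|\int p_x^2\,dx .
\eeq
We obtain \eqref{basic2} by letting $\eps\to0$, and then $b\to\infty$.
\end{proof}

\subsection{Interactions of fronts}
This subsection only concerns states. Positions will be assigned later.

A \emph{front} of the family $i\in\{1,2\}$ joins a state $(V(p_f),u_f)$ ahead of it to a state $(V(p_b),u_b)$ behind it. Here ``ahead'' means on the left if $i=1$, and on the right if $i=2$. Its strength is $\delta:=\ln(p_b/p_f)\ne0$. We require that the velocity on the left minus the velocity on the right be
\[
\varphi:=\begin{cases}\sqrt{(p_b-p_f)(V(p_f)-V(p_b))}&\mbox{if }\delta>0\quad\mbox{(shock)},\\[1mm]
\displaystyle\int_{p_f}^{p_b}\sqrt{|V'(q)|}\,dq&\mbox{if }\delta<0\quad\mbox{(rarefaction)}.\end{cases}
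\]
Its speed is $\sigma:=(p_b-p_f)/(u_b-u_f)$, which is negative for $i=1$ and positive for $i=2$. For a shock, this is the Rankine-Hugoniot speed. For a rarefaction, $|\sigma|$ is the sound speed $|V'(q)|^{-1/2}$ at some $q$ between $p_b$ and $p_f$.

A \emph{pattern} is a finite sequence of states joined by fronts. Two fronts are \emph{approaching} if they are a 2-front on the left of a 1-front, or if they have the same family and at least one is a shock.

Fix $\nu,\vartheta\in(0,1)$, and a piecewise constant $W_0\in\cB_M$ with finitely many jumps such that $\|W_0-U_0\|_{L^1}\le\nu$. The initial pattern is obtained by solving the Riemann problems of $W_0$, and dividing the rarefactions into fronts with $|\delta|\le\nu$. An \emph{interaction} replaces two adjacent approaching fronts, of strengths $\delta'$ and $\delta''$, as follows. Waves of zero strength are omitted.
\begin{enumerate}[(R1)]
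\item If they have different families, or if $|\delta'\delta''|\ge\vartheta$, we use the solution of the Riemann problem. An outgoing rarefaction with $|\delta|>2\nu$ is divided into $\lceil|\delta|/\nu\rceil$ fronts of equal strength. We put $\omega=0$.
\item Otherwise we use one front of the same family, with strength $\delta'+\delta''$ and the same left state. This reproduces the pressure on the right, but gives a velocity lower by some $\omega\in\bbr$. We subtract $\omega$ from the velocities of all the states further to the right. Their fronts keep their strengths and speeds.
\end{enumerate}
We denote by $\delta_i$ the strength of the outgoing $i$-wave, and by $\bar\delta_i$ the sum of the strengths of the incoming $i$-fronts.

The next lemma is a version of the estimates of \cite{Nishida,NiSm}. The use of different coefficients for shocks and rarefactions is as in \cite{AC}.

\begin{lemma}\label{lem:front}
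There exists $\gamma_0=\gamma_0(M)>1$ such that, for $1\le\gamma\le\gamma_0$ and along any sequence of interactions, no vacuum appears and the following hold.
\begin{enumerate}[(i)]
\item Every pattern satisfies $\sum|\delta|\le8M$.
\item At every interaction, $|\delta_1-\bar\delta_1|+|\delta_2-\bar\delta_2|+|\omega|\le C|\delta'\delta''|$. The sum of $|\delta'\delta''|$ over all interactions is at most $C$.
\item The number of fronts and the number of interactions of type (R2) are bounded by some $N$ independent of $\vartheta$. The total number of interactions is bounded by some $N_*$. Neither $N$ nor $N_*$ depends on the sequence.
\end{enumerate}
\end{lemma}
\begin{proof}
{\bf Step 1)} Let $\gamma=1$. Then $\varphi=\delta+f(\delta)$, where $f=0$ for $\delta\le0$ and $f=2\sinh(\delta/2)-\delta$ for $\delta>0$. The function $f$ is convex and nondecreasing. The Riemann problem reads
\[
\delta_1-\delta_2=\ln(p_R/p_L),\qquad \varphi(\delta_1)+\varphi(\delta_2)=u_L-u_R .
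\]
It has a unique solution, the Jacobian is invertible, and $|\delta_1|+|\delta_2|\le|\ln(p_R/p_L)|+|u_L-u_R|$.

Put $\varsigma:=1/(2\cosh4M)$ and $\varkappa:=\varsigma/(16M)$, and define
\[
\mathcal L:=\sum_{\rm shocks}\delta+(1-\varsigma)\sum_{\rm rarefactions}|\delta|,\qquad
\mathcal Q:=\sum_{\rm approaching\ pairs}|\delta\tilde\delta| .
\]
Consider an interaction in a pattern that satisfies (i). For different families, and for (R2), we have $\delta_i=\bar\delta_i$ and $\Delta\mathcal L\le0$, and we set $d=0$. Otherwise, let $d$ be the strength of the reflected wave. The transmitted one has strength $\delta^+=\delta'+\delta''+d$, and
\[
2d+f(d)+f(\delta^+)=f(\delta')+f(\delta'').
\]
If $\delta',\delta''>0$, the superadditivity of $f$ gives $d\le0$, and then $\delta^+>0$. Hence $\Delta\mathcal L=-\varsigma|d|$. If, say, $\delta'>0>\delta''$, then $d>0$ and $r:=\delta'-\max(\delta^+,0)>0$. Moreover $2d\le(\cosh4M-1)r$, so that
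\[
\Delta\mathcal L=(d-r)-(1-\varsigma)(r+d)=\varsigma d-(2-\varsigma)r\le-\varsigma d .
\]
Since $|\delta|$ and $\max(\delta,0)$ are subadditive, we also have
\[
\Delta\mathcal Q\le-|\delta'\delta''|+8M\sum_i|\delta_i-\bar\delta_i|=-|\delta'\delta''|+16M|d| .
\]
Thus $\Delta(\mathcal L+\varkappa\mathcal Q)\le-\varkappa|\delta'\delta''|$ in every case.

{\bf Step 2)} The function $\varphi$ is $C^2$ in $(\delta,p_f)$, and converges in $C^2_{loc}$ to the isothermal one as $\gamma\to1$. By the implicit function theorem, the same holds for the solution of the Riemann problem. For $\gamma$ close to $1$, the initial pattern therefore has $\sum|\delta|\le2M$.

The functions $\delta_i-\bar\delta_i$ and $\omega$ are $C^2$ in $(\delta',\delta'')$, and vanish when $\delta'\delta''=0$. This gives the first part of (ii). It also shows that, under (i), $\delta_i$ differs from its isothermal value by $o(1)|\delta'\delta''|$ as $\gamma\to1$. Choosing $\gamma_0$ close to $1$, we get
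\[
\Delta(\mathcal L+\varkappa\mathcal Q)\le-\tfrac\varkappa2|\delta'\delta''| .
\]
Initially $\mathcal L+\varkappa\mathcal Q\le4M$, and always $\sum|\delta|\le2\mathcal L$. Hence (i) and (ii) follow by induction.

{\bf Step 3)} The number of fronts increases only when a rarefaction is divided. Consider the sum of $(|\delta|-\nu)_+$ over the rarefactions. It is zero initially, and an interaction increases it by at most $C|\delta'\delta''|$. Dividing a rarefaction decreases it by $|\delta|-\nu\ge|\delta|/2$, and adds at most $|\delta|/\nu$ fronts. So at most $C/\nu$ fronts are ever added. Since (R2) removes a front, we obtain $N$.

By (ii), at most $C/\vartheta$ interactions of type (R1) involve two fronts of the same family. Finally, an interaction of different families without division decreases the number of pairs formed by a 2-front on the left of a 1-front. At most $N^2$ of these can occur in succession, which gives $N_*$.
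\end{proof}

We now fix $\vartheta:=\nu/N$, so that
\beq\label{sum-omega}
\sum_{\rm interactions}|\omega|\le C\nu .
\eeq

\subsection{Viscous layers and the weighted relative entropy}
We place the fronts of a pattern, in their order, on disjoint compact intervals called \emph{layers}. We define continuous functions $P,H$ as follows. Between the layers, they are the pressures and the velocities of the pattern. In a layer, $P$ is strictly monotone and
\[
H=u_f+(P-p_f)/\sigma .
\]
We denote by $X(t,q)$ the point of the layer where $P=q$, and put $J:=|\partial_qX|$. The levels will move by
\beq\label{ode}
\partial_tX(t,q)=\sigma\,s(t,q),\qquad s>0,
\eeq
so that $P_t=-\sigma sP_x$.

The velocity removed by (R2) is restored as follows. Fix a smooth nondecreasing $\chi$ that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Each past interaction will have a point $y_0$ attached to it, and we set
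\[
\Omega:=\sum_{\rm past\ interactions}\omega\,\chi\big(y(t,x)-y_0\big),\qquad \hat U:=(V(P),\,H+\Omega).
\]

For a shock, let $p_*:=\frac{99}{100}p_f$ and $n:=1+1/\gamma\le2$. For $q\in[p_f,p_b]$, we put
\[
k:=q-p_*,\qquad \tau:=\frac kq,\qquad \kappa:=\sigma^2|V'(q)|,\qquad
g:=|\sigma|\big(V(p_f)-V(q)\big)-\frac{q-p_f}{|\sigma|}.
\]
The exact viscous profile corresponds to $J=\eps/g$. We have $\tau\le\bar\tau:=1-\frac12e^{-8M}$, and
\beq\label{g}
g'=\frac{\kappa-1}{|\sigma|},\qquad c\,(q-p_f)(p_b-q)\le g\le C(q-p_f)(p_b-q).
\eeq
Each shock will be labeled \emph{weak} or \emph{strong}. Weak shocks have $\delta\le\delta_0$, and strong shocks have $\delta>\delta_0/2$. We set
\[
\lambda:=\frac{250}{n}\quad\mbox{(weak)},\qquad \lambda:=\frac1{2\bar\tau}\quad\mbox{(strong)} .
\]
As $\delta\to0$ we have $\kappa\to1$, $\tau\to1/100$ and $n\tau\lambda\to5/2$. We can thus fix $\delta_0>0$ such that every weak shock satisfies
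\beq\label{weak}
\frac{n\tau\lambda}{(1-\tau)^3}\le\frac{21}8,\qquad \kappa\le\frac76,\qquad
1+\kappa+\frac{9\lambda}{10}(2\kappa-2-n\tau\kappa)\le0 .
\eeq
The solution enters through
\[
z(t,q):=\frac{p(t,X(t,q))-p_*}{k},\qquad Y:=\frac{z^2-1}2,\qquad S:=1+\frac Y\lambda\ \ge\ 1-\frac1{2\lambda}>0 .
\]

There are three kinds of layers. A layer is called \emph{fresh} when it has its initial shape.
\begin{itemize}
\item \emph{Rarefaction.} The layer has length $\sqrt\eps$, $P$ is affine, and $s=1$.
\item \emph{Weak shock.} We put $K:=[p_f,p_b]$, and $s=S$ on $K$. A fresh layer has length $\eps$, with $P$ affine.
\item \emph{Strong shock.} We write $q=p_f+\xi(p_b-p_f)$, and let $K$ be the set where $\xi_0\le\xi\le1-\xi_0$. The small constant $\xi_0$ is fixed in Proposition \ref{prop:layer}. We take $s=S$ on $K$. On the two remaining intervals, the \emph{tails}, $J=\eps/(g+\eps)$ and $s$ equals the value of $S$ at the adjacent endpoint of $K$. A fresh layer has $J=\eps/(g+\eps)$ on $K$ as well.
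\end{itemize}
By \eqref{g}, the tails and the fresh strong layers have length $O(\eps|\ln\eps|)$, hence less than $\sqrt\eps$.

For $q\in K$, \eqref{ode} is an ordinary differential equation whose right-hand side is $C^1$ and Lipschitz in $(X,q)$. Since $\partial_qX=-(\mathrm{sgn}\,\sigma)J$, we have
\beq\label{Jt}
J_t=-|\sigma|\,S_q=\frac{\sigma zp_x}{\lambda k}J+\frac{|\sigma|z^2}{\lambda k}.
\eeq
Thus $J$ stays positive, and the levels never cross.

We define the weight $a(t,x)$ as the product, over the shocks, of the factors equal to $1$ behind the layer, to $(p_b-p_*)/(P-p_*)$ in the layer, and to $e^{\ell(\delta)}$ ahead of it. Here
\[
\ell(\delta):=\ln\big(1+100(e^\delta-1)\big)\quad(\delta>0),\qquad \ell(\delta):=0\quad(\delta\le0).
\]
The function $\ell$ is Lipschitz, satisfies $\ell(\delta)\ge\delta$, and is subadditive because it is nondecreasing, and concave on $[0,\infty)$. Hence $a$ is continuous and $1\le a\le C$. In a shock layer $a=A/k$, where $A\in[c,C]$ is constant between interactions. Notice that
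\beq\label{mono}
\mbox{in every layer, $a$ and $aP$ are nondecreasing in the direction of motion.}
\eeq
With $\Phi(r):=r-1-\ln r\ge0$, our functional is
\beq\label{E}
\cE:=\int_\bbr a\,\eta(U|\hat U)\,dx+\sum_{\rm shocks}A\,\cC,\qquad
\cC:=\frac{\lambda\eps}{|\sigma|}\int_K\Phi\Big(\frac{gJ}\eps\Big)dq .
\eeq
For a strong shock, $g\ge c$ on $K$. Since $r\le2\Phi(r)+2$, it follows that
\beq\label{width}
\mbox{the length of a strong layer is at most }C(\cC+\sqrt\eps).
\eeq

The sign of $\cE'$ will come from a lower bound for
\[
F(z,q):=\int_1^z\zeta\,\big(1+\tau(\zeta-1)\big)^{-n}d\zeta ,\qquad z>1-\frac1\tau .
\]
This range of $z$ corresponds to $p>0$.

\begin{lemma}\label{lem:point}
For all $z>1-1/\tau$,
\[
F\ge\frac YS\quad\mbox{(strong shocks)},\qquad
F\ge\frac YS-\frac{3\lambda}4\Big(\frac{S-1}S\Big)^2\quad\mbox{(weak shocks)}.
\]
\end{lemma}
\begin{proof}
Put $r(\zeta):=1+\tau(\zeta-1)$. Since $r$ is increasing, $F(z)\ge F(|z|)$. As $Y$ and $S$ are even, we may assume $z\ge0$. Notice that $dF=r^{-n}dY$ and $d(Y/S)=S^{-2}dY$.

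For a strong shock, $S(\zeta)=1+\bar\tau(\zeta^2-1)$. Hence $1\le r\le S$ for $\zeta\ge1$, and $S\le r\le1$ for $0\le\zeta\le1$. Since $n\le2$, we get $r^{-n}\ge S^{-2}$ in the first case, and $r^{-n}\le S^{-2}$ in the second. Integration from $1$ to $z$ gives the claim.

Consider a weak shock. For $\zeta\ge1$, Bernoulli's inequality and $n\tau\lambda\le3$ give $r^n\le(1+n\tau(\zeta-1)/3)^3\le S^3$. Thus, for $z\ge1$,
\[
F\ge\frac\lambda2(1-S^{-2})=\frac YS-\frac\lambda2\Big(\frac{S-1}S\Big)^2 .
\]
For $0\le z\le1$, we use $r^{-n}-1\le n\tau(1-\tau)^{-3}(1-\zeta)$ and
\[
\int_z^1\zeta(1-\zeta)\,d\zeta=\frac{(1-z)^2(1+2z)}6\le\frac23Y^2 .
\]
By \eqref{weak}, this gives $F\ge Y-\frac74Y^2/\lambda$. Since $S\le1$, we also have $Y/S=Y-Y^2/(\lambda S)\le Y-Y^2/\lambda$. Therefore $Y/S-F\le\frac34\lambda(S-1)^2$, which implies the claim.
\end{proof}

Let $\dd(s):=(\sqrt s-1)^2$. This function is convex, and $\dd(s)\le(s-1)^2/s$.

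\begin{proposition}\label{prop:layer}
If $\xi_0=\xi_0(M,\gamma)$ is small, then, as long as the layers are disjoint,
\[
\frac{d\cE}{dt}+c\sum_{\rm shocks}\int_{p_f}^{p_b}\dd(s)\,dq\le
C\nu^2+CN\big(\sqrt\eps+\eps\|p\|_{L^\infty}^2\big)+C\int_\bbr\big(|\pi\Omega_x|+|\psi\Omega_t|\big)dx .
\]
\end{proposition}
\begin{proof}
By \eqref{rel},
\[
\frac d{dt}\int a\eta\,dx=\int\mathcal H\,dx-\eps\int(a\pi)_xp_x\,dx-\int a(\pi\Omega_x+\psi\Omega_t)\,dx,
\]
where
\[
\mathcal H:=a_t\eta+a_x\pi\psi-a\big(\pi H_x+\psi(H_t+P_x)-P_t(v-V(P))\big).
\]
Between the layers, $\mathcal H=0$ and $(a\pi)_xp_x=ap_x^2\ge0$. It remains to estimate the first two integrals on each layer.

{\bf Step 1)} In a rarefaction layer, $a$ is constant and
\[
\mathcal H=-a\frac{P_x}\sigma\big(\Theta(v)-\Theta(V(P))\big),\qquad \Theta(v):=p(v)+\sigma^2v .
\]
Here $P_x/\sigma>0$, and the convex function $\Theta$ has its minimum between $V(p_f)$ and $V(p_b)$. Hence $\Theta(v)-\Theta(V(P))\ge-C\delta^2$, and $\int\mathcal H\,dx\le C|\delta|^3\le C\nu^2|\delta|$. The viscous term is
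\[
-\eps a\int(p_x-P_x)p_x\,dx\le\frac{\eps a}4\int P_x^2\,dx\le C\sqrt\eps .
\]

{\bf Step 2)} In a shock layer we use $q$ as the variable, and put $\varpi:=\sigma\psi/k$ and $G:=\eps/J$. We have
\beq\label{Fid}
e(v)-e(V(q))+p_*(v-V(q))=\int_q^p(q'-p_*)|V'(q')|\,dq'=\frac{k^2}{\sigma^2}\kappa F .
\eeq
Using $a=A/k$, $P_t=-\sigma sP_x$, $H_x=P_x/\sigma<0$ and $\pi=k(z-1)$, we find
\begin{align*}
\int\mathcal H\,dx&=\frac A{|\sigma|}\int_{p_f}^{p_b}\Big(-\frac s2\varpi^2+(z-s)\varpi+z-1-s\kappa F\Big)dq\\
&\le\frac A{|\sigma|}\int_{p_f}^{p_b}\Big(\frac{z^2}{2s}+\frac s2-1-s\kappa F\Big)dq .
\end{align*}
Since $a\pi=A(z-1)$ and $p_x=kz_x+zP_x$, the viscous term is
\[
-\eps\int(a\pi)_xp_x\,dx=-A\int_{p_f}^{p_b}G\,(kz_q^2+Y_q)\,dq .
\]
By \eqref{Jt} and $\lambda S_q=Y_q$,
\[
\frac{d\cC}{dt}=\frac\lambda{|\sigma|}\int_K(g-G)J_t\,dq=\int_K(G-g)Y_q\,dq .
\]
On the tails $G-g=\eps$, so that $K$ can be replaced by $[p_f,p_b]$ in the last integral, with an error $O(\eps+\eps\|p\|_{L^\infty}^2)$. The terms $GY_q$ then cancel, and \eqref{g} gives $-\int gY_q\,dq=|\sigma|^{-1}\int(\kappa-1)Y\,dq$. Hence the contribution of the shock to $\cE'$ is at most
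\beq\label{key}
\frac A{|\sigma|}\int_{p_f}^{p_b}R\,dq-A\int_{p_f}^{p_b}Gkz_q^2\,dq+C\eps\big(1+\|p\|_{L^\infty}^2\big),
\eeq
where, since $z^2=1+2Y$,
\[
R:=\frac{(s-1)^2}{2s}-\frac{s-1}s\,Y+\kappa(Y-sF).
\]

{\bf Step 3)} On $K$ we have $s=S$ and $Y=\lambda(s-1)$, so that
\[
R=-\Big(\lambda-\frac12\Big)\frac{(s-1)^2}s+\kappa s\Big(\frac YS-F\Big).
\]
Lemma \ref{lem:point} gives $R\le-c\,\dd(s)$. Indeed, $\lambda>1/2$ for a strong shock, and $\lambda-\frac12-\frac34\kappa\lambda\ge1$ for a weak shock.

{\bf Step 4)} Consider a tail of a strong shock, adjacent to the endpoint $q_1$ of $K$. Lemma \ref{lem:point} and $Y=\lambda(S-1)$ give
\[
R\le-\Big(\lambda-\frac12\Big)\frac{(s-1)^2}s+\lambda(S-s)\Big(\kappa\frac{S-1}S-\frac{s-1}s\Big).
\]
Let $b:=|\sqrt S-1|+|\sqrt s-1|$. Since $S,s\ge c$, the last bracket is bounded by $C\min(1,b)$ in absolute value. Moreover $|S-s|\le(2+b)|\sqrt S-\sqrt s|$. So the last term is at most
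\[
C|\sqrt S-\sqrt s|\,\big(|\sqrt s-1|+|\sqrt S-\sqrt s|\big).
\]
As $\sqrt S$ is a $1$-Lipschitz function of $z$, Young's inequality yields
\[
R\le-c\,\dd(s)+C|z(q)-z(q_1)|^2,
\]
with constants independent of $\xi_0$. On the tail $[p_f,q_1]$ we have $G\ge g\ge c(q-p_f)$. By the Cauchy-Schwarz inequality,
\begin{align*}
\int_{p_f}^{q_1}|z(q)-z(q_1)|^2dq&\le C\int_{p_f}^{q_1}\ln\frac{q_1-p_f}{q-p_f}\,dq\int_{p_f}^{q_1}Gkz_q^2\,dq\\
&\le C\xi_0\int_{p_f}^{q_1}Gkz_q^2\,dq .
\end{align*}
The other tail is treated in the same way. For small $\xi_0$, these terms are absorbed by the second term of \eqref{key}. Summing over the layers completes the proof.
\end{proof}

\subsection{Thinning of weak layers}

\begin{lemma}\label{lem:thin}
Consider a weak shock whose layer is at distance more than $\eps$ from the others. For $q\in[p_f,p_b]$, let $\cE^q$ be the value of \eqref{E} after this layer is replaced by a fresh one with rear end at $X(t,q)$. Then there is a probability measure $\mathfrak m$ on $[p_f,p_b]$, with density at most $C/\delta$, such that
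\[
\int\cE^q\,d\mathfrak m(q)\le\cE+C\eps .
\]
\end{lemma}
\begin{proof}
Fix $t$. For every $x$ and every $q\in[p_f,p_b]$, let
\[
\Gamma(x,q):=\frac1k\,\eta\Big(U(x)\,\Big|\,\big(V(q),\ u_f+(q-p_f)/\sigma+\Omega(x)\big)\Big).
\]
Thus $a\eta=A\Gamma(x,P(x))$ in the layer and in the two adjacent gaps. With $\psi,\varpi,z$ now evaluated at $(x,q)$, \eqref{Fid} gives
\beq\label{Gq}
\sigma^2\partial_q\Gamma=-\tfrac12\varpi^2-\varpi-\kappa F\le C .
\eeq
The bound holds because $F\ge F|_{z=0}\ge-\frac12(1-\bar\tau)^{-2}$, and it is valid for strong shocks too.

Since $k(\varpi+1)=\sigma\psi+k$ does not depend on $q$, \eqref{Gq} and \eqref{Fid} give the first of the identities
\[
\partial_q(k^2\partial_q\Gamma)=\frac k{\sigma^2}(1+\kappa),\qquad
\partial_q\Big(\frac{k^2g'}{|\sigma|}\Big)=\frac k{\sigma^2}(2\kappa-2-n\tau\kappa).
\]
The second follows from \eqref{g}. By the last condition in \eqref{weak}, $\Gamma+\frac{9\lambda}{10|\sigma|}g$ is therefore a concave function of $1/k$. Let $\mathfrak m$ be the probability measure proportional to $dq/k^2$. As $g$ vanishes at both ends, the concavity yields
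\[
\Gamma(x,q)+\frac{9\lambda}{10|\sigma|}g(q)\ge\mathfrak m([q,p_b])\,\Gamma(x,p_f)+\mathfrak m([p_f,q])\,\Gamma(x,p_b).
\]
We take $q=P(x)$ and integrate over the layer. A point $x$ is ahead of $X(t,q')$ exactly when $q'>P(x)$. By Fubini's theorem, the right-hand side becomes the $\mathfrak m$-average over $q'$ of the integrals of $\Gamma$ for a sharp jump at $X(t,q')$. On the left-hand side, $\frac9{10}r\le\Phi(r)+C$ gives
\[
\frac{9\lambda}{10|\sigma|}\int g(P)\,dx\le\cC+C\eps .
\]

Finally, replacing a sharp jump by a layer of length $\eps$ just ahead of it increases $P$. By \eqref{Gq}, this costs at most $C\eps$. By \eqref{g}, the fresh layer has $\cC\le C\eps\delta(1+|\ln\delta|)\le C\eps$.
\end{proof}

\subsection{Change of the functional at an interaction}
In the initial pattern, a shock is labeled strong if $\delta>\delta_0$. An outgoing $i$-shock is labeled strong if $\delta>\delta_0$, or if $\delta>\delta_0/2$ and one of the incoming $i$-fronts is strong. All other shocks are weak. We distinguish three cases of interaction:
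\begin{enumerate}[(A)]
\item no incoming front is strong;
\item exactly one is strong, and the outgoing wave of its family is a strong shock;
\item all the others.
\end{enumerate}
We put $\iota:=|\delta'\delta''|$ in cases (A) and (B), and $\iota:=1$ in case (C). We claim that
\beq\label{sum-iota}
\sum_{\rm interactions}\iota\le C .
\eeq
By Lemma \ref{lem:front}(ii), it is enough to count the interactions of case (C), and at most $C$ of them involve two strong shocks. In each remaining one, a strong shock loses its label or disappears. We trace this shock backward through interactions of case (B). At most $C$ of these disjoint chains start from an interaction of two strong shocks. Along any other chain, the strength falls from above $\delta_0$ to at most $\delta_0/2$. Each interaction of the chain changes it by at most $C|\delta'\delta''|$, because one incoming strength exceeds $\delta_0/2$. Hence the number of chains is bounded, which proves \eqref{sum-iota}.

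Each interaction will also have a point $x_0$ attached to it. Given a position for each front in its layer, let $W$ be the piecewise constant function having the states of the pattern and jumps at these positions, with $\sum\omega\mathbf 1_{\{x>x_0\}}$ added to its velocity.

\begin{lemma}\label{lem:inter}
Let $w\in(0,1]$, and let $\eps$ be small in terms of $w$ and $N$. Assume that all weak layers are fresh, that all gaps between layers are at least $w/2$, and that two adjacent approaching fronts are separated by a gap at most $w$. Then the pattern after their interaction can be given layers with all gaps larger than $w/(16N)$, such that the old and new values satisfy
\begin{align}
\cE^+&\le\big(1+C\iota+C\sqrt w\big)\cE+C\sqrt w+C_0|\omega|,\label{jumpE}\\
\|W^+-W\|_{L^1}&\le C\iota\,\cE+Cw .\label{jumpW}
\end{align}
\end{lemma}
\begin{proof}
Let $I$ be the convex hull of the two incoming layers, and let $I^*$ be $I$ enlarged by $w/4$ on each side. By \eqref{width},
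\beq\label{hull}
|I^*|\le2w\quad\mbox{in case (A)},\qquad |I^*|\le C(\cE+w)\quad\mbox{in all cases}.
\eeq
We pick $x_0\in I$ and put $y_0:=y(t,x_0)$. We first estimate $\cE^+$ with $\omega\mathbf 1_{\{x>x_0\}}$ in place of the new term $\omega\chi(y-y_0)$ of $\Omega$. These two functions differ only on $B(t,y_0)$, so that by \eqref{basic1} the replacement changes $\cE^+$ by at most $C_0|\omega|$. With this convention, $\hat U^+=\hat U$ and $W^+=W$ outside $I^*$.

{\bf Cases (A) and (C))} We give fresh, equally spaced layers to the outgoing 1-fronts in the left component of $I^*\setminus I$, and to the outgoing 2-fronts in the right component. We claim that, with $\theta:=e^{C|\delta'\delta''|}$,
\beq\label{weights}
a^+\le\theta a,\qquad a^+P^+\le\theta aP\qquad\mbox{on }\bbr .
\eeq
By Lemma \ref{lem:front}(ii) and the properties of $\ell$, the number $\ell(\delta_i)$ exceeds the sum of $\ell$ over the incoming $i$-fronts by at most $C|\delta'\delta''|$. This proves \eqref{weights} outside $I^*$. By \eqref{mono}, it extends to $I^*\setminus I$.

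On $I$, we have $a^+=a^\circ\le a$, where $a^\circ$ is the factor due to the other shocks, and $P^+$ is constant. If the incoming fronts have the same family, \eqref{mono} gives $aP\ge a^\circ\underline P$, where $\underline P$ is the pressure behind both of them, and $P^+\le\theta\underline P$. If they have different families, let $P_m$ be the pressure between them. Then \eqref{mono} and $\ell(\delta)\ge\delta$ give
\[
aP\ge a^\circ P_m\min\big(e^{\delta'+\ell(\delta'')},\,e^{\delta''+\ell(\delta')}\big)\ge a^\circ P_me^{\delta'+\delta''},
\]
while $P^+\le\theta P_me^{\delta'+\delta''}$. This proves \eqref{weights}.

We apply \eqref{change2} on $I^*$. The constants $A$ of the other shocks grow at most by the factor $\theta$, and the fresh layers have $\cC\le C\eps$. Therefore
\[
\cE^+\le\theta\cE+C\big(|I^*|+\sqrt{|I^*|\,\cE}\big)+C\eps,\qquad \|W^+-W\|_{L^1}\le C|I^*| .
\]
In view of \eqref{hull}, this gives \eqref{jumpE} and \eqref{jumpW}.

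{\bf Case (B))} Let $\delta'$ be the strength of the strong shock, so that $|\delta''|\le C\iota$. The outgoing fronts of the other family are placed as above. For the outgoing strong shock, we first keep the old position $X$ as a function of $\xi\in[0,1]$. Its end states change by $O(\iota)$, and the other waves have size $O(\iota)$. Hence
\[
|\hat U^+-\hat U|\le C\iota\,\mathbf 1_{I^*},\qquad |\ln(a^+/a)|\le C\iota .
\]
On $K$, the product $gJ$ changes by a factor $e^{O(\iota)}$, so that $\cC^+\le(1+C\iota)\cC+C\eps$. By \eqref{change1} and \eqref{hull}, the functional increases by at most $C\iota(\cE+w)+C\eps$.

It remains to give the tails their prescribed shape. We translate the levels in $K$ forward by $\sqrt\eps$, and attach the new tails. Every level then moves forward by a distance in $[0,2\sqrt\eps]$. Thus $P$ increases, and $\cC$ does not change. By \eqref{Gq}, this costs at most $C\sqrt\eps$, and \eqref{jumpE} follows.

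For a strong shock, we always choose as its position the mean $\int_0^1X\,d\xi$. It has moved by at most $2\sqrt\eps$, so that $\|W^+-W\|_{L^1}\le C\iota|I^*|+C\sqrt\eps$. This gives \eqref{jumpW}.
\end{proof}

\subsection{Uniform approximation by BV functions}

\begin{proposition}\label{prop:approx}
Let $1\le\gamma\le\gamma_0$, $T>0$ and $\nu\in(0,1)$. For every sufficiently small $\eps$, there is a function $W$ on $[0,T]\times\bbr$ with the following properties.
\begin{enumerate}[(i)]
\item $W(t)$ is piecewise constant, $W(t)\in\cB_C$, and $\|W(0)-U_0\|_{L^1}\le C\nu$.
\item Apart from finitely many times, the jumps of $W$ move along Lipschitz curves $x_j(t)$. They are shocks with $\dot x_j/\sigma_j>0$, rarefaction fronts with $|\delta_j|\le2\nu$ and $\dot x_j=\sigma_j$, and stationary jumps of the velocity of total size at most $C\nu$.
\item We have
\beq\label{close}
\sup_{0\le t\le T}\int_\bbr\eta(U|W)\,dx\le CE_0+C_0\nu,
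\eeq
and
\beq\label{defect}
\begin{aligned}
\cR&:=\int_0^T\sum_{\rm shocks}\delta_j|\dot x_j-\sigma_j|\,dt+\sum_t\|W(t+)-W(t-)\|_{L^1}\\
&\le C\big(E_0+\sqrt{TE_0}\big)+C_0\sqrt\nu .
\end{aligned}
\eeq
\end{enumerate}
\end{proposition}
\begin{proof}
{\bf Step 1)} We choose $w_0\le\nu^2/(N+N_*)^2$ smaller than the distances between the jumps of $W_0$, and put $w_m:=w_0(16N)^{-m}$ for $1\le m\le N_*+1$. None of these numbers depends on $\eps$. Below, $o(1)$ refers to $\eps\to0$ with $\nu$ fixed.

At $t=0$, we give each front a fresh layer within distance $w_0/4$ of its jump, with all gaps larger than $w_1$. Then $\|\hat U(0)-U_0\|_{L^1}\le C\nu$, and \eqref{change1} gives $\cE(0)\le C(E_0+\nu)+o(1)$.

Suppose that $m-1$ interactions have occurred before the time $t_0$, and that all gaps are larger than $w_m$. All the speeds in \eqref{ode} are bounded by $\Lambda(t):=C(1+\|p(t)\|_{L^\infty}^2)$. One \emph{step} consists of three operations.
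\begin{itemize}
\item We move the layers until the time $t_1$ at which $\int_{t_0}^{t_1}\Lambda\,dt=w_m/8$, or until $T$.
\item We replace each weak layer by a fresh one, as in Lemma \ref{lem:thin}, at a level chosen in Step 2. All gaps are still at least $w_m/2$.
\item If some gap is at most $w_m$, we apply Lemma \ref{lem:inter} to one such gap, with $w=w_m$. All gaps are then larger than $w_{m+1}$.
\end{itemize}
In the last operation the two fronts are indeed approaching, because no other gap can decrease between interactions. A 1-front on the left of a 2-front moves away from it, since $s>0$ and thinning never moves a rear end backward. Of two adjacent rarefactions of the same family, the one ahead is faster.

By Lemma \ref{lem:front}(iii), we always have $m\le N_*+1$. Thus $T$ is reached, and by \eqref{basic2},
\beq\label{steps}
\eps\cdot(\mbox{number of steps})\le\eps+\frac{8\eps}{w_{N_*+1}}\int_0^T\Lambda\,dt=o(1).
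\eeq

{\bf Step 2)} We define the positions on a step $[t_0,t_1]$. For a rarefaction, $x_j$ is the midpoint of the layer. For a strong shock it is the mean of $X$, and Jensen's inequality gives $\delta_j\dd(\dot x_j/\sigma_j)\le C\int\dd(s)\,dq$.

For a weak shock, let $D(q):=\int_{t_0}^{t_1}\dd(s(t,q))\,dt$, and let $c$ be the constant of Proposition \ref{prop:layer}. By Lemma \ref{lem:thin}, for a small $c_1=c_1(M,\gamma)>0$ there is a level $q_j$ such that
\[
\cE^{q_j}+c_1\delta_jD(q_j)\le\cE+c\int_{p_f}^{p_b}D(q)\,dq+C\eps .
\]
Indeed, this inequality holds on average with respect to $\mathfrak m$. We thin the layer at this level, and put $x_j(t):=X(t,q_j)$ on the whole step. This defines $W$, and (i) and (ii) follow from Lemma \ref{lem:front} and \eqref{sum-omega}.

{\bf Step 3)} Let
\[
\mathcal D:=\int_0^T\sum_{\rm shocks}\delta_j\,\dd(\dot x_j/\sigma_j)\,dt .
\]
We have $\Omega_x=\sum\omega\chi'v$ and $\Omega_t=\sum\omega\chi'(h-\eps p_x)$. By Lemma \ref{lem:basic} and \eqref{sum-omega}, the time integral of the right-hand side in Proposition \ref{prop:layer} is at most $C_0\nu+o(1)$. By \eqref{steps}, the errors $C\eps$ of Step 2 add up to $o(1)$. By \eqref{sum-iota} and $N_*\sqrt{w_0}\le\nu$, the product of the factors in \eqref{jumpE} is at most $C$. The additive terms there add up to at most $C_0\nu$. Consequently, for small $\eps$,
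\beq\label{total}
\sup_{0\le t\le T}\cE(t)+\mathcal D\le CE_0+C_0\nu .
\eeq

{\bf Step 4)} Since $|s-1|\le2\sqrt{\dd(s)}+\dd(s)$ and $\sum|\delta_j|\le8M$, the first term of $\cR$ is at most $C(\sqrt{T\mathcal D}+\mathcal D)$. Thinning moves the position of a weak shock by at most $\eps$ from one step to the next, which contributes $o(1)$ to $\cR$ by \eqref{steps}. The interactions contribute at most $C\sup\cE+CN_*w_0$, by \eqref{jumpW} and \eqref{sum-iota}. With \eqref{total}, this proves \eqref{defect}.

We next claim that, at all times after an interaction,
\[
\|\chi(y-y_0)-\mathbf 1_{\{x>x_0\}}\|_{L^1}\le C_0 .
\]
The function $\chi(y-y_0)$ increases from $0$ to $1$ within the interval $B(t,y_0)$, of length at most $C_0$. So it suffices to bound $\int(\chi(y-y_0)-\mathbf 1_{\{x>x_0\}})\,dx$. This integral is bounded by $C_0$ at the time of the interaction. Its derivative $\int\chi'u\,dx$ is bounded in $L^1(0,T)$ by \eqref{basic1}, and the claim follows.

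The weak and rarefaction layers have length at most $w_0$, and there are at most $C$ strong layers. By \eqref{width} and \eqref{sum-omega},
\[
\|\hat U-W\|_{L^1}\le C\cE+CNw_0+C_0\nu .
\]
Now \eqref{close} follows from \eqref{change1} and \eqref{total}.
\end{proof}

\subsection{Conclusion}
We recall the well-posedness result for the isothermal Euler system. By the finite speed of propagation, the behavior of the data at infinity plays no role in it.

\begin{proposition}\cite{Nishida,CR}\label{prop:CR}
Let $\gamma=1$. There is a semigroup $\cS_t$ on $\bigcup_M\cB_M$ whose trajectories are entropy solutions of \eqref{Euler}, with the following properties. For every $M$ there are $M'$ and $L$ such that $\cS_t\cB_M\subset\cB_{M'}$ and
\[
\|\cS_tW_1-\cS_{t'}W_2\|_{L^1}\le L\big(\|W_1-W_2\|_{L^1}+|t-t'|\big),\qquad\forall\,W_1,W_2\in\cB_M .
\]
If $W_1$ is piecewise constant, then for small $t$, $\cS_tW_1$ is obtained by solving the Riemann problems at its jumps.
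\end{proposition}

{\bf Proof of Theorem \ref{thm:main}.} Let $W$ be as in Proposition \ref{prop:approx}. For almost every $t$, its jumps are at distinct points, once stationary jumps at the same point are combined. Comparing each jump with its Riemann solution, we get
\[
\limsup_{r\to0+}\frac{\|W(t+r)-\cS_rW(t)\|_{L^1}}r\le C\sum_{\rm shocks}\delta_j|\dot x_j-\sigma_j|+C\sum_{\rm rarefactions}\delta_j^2+C\nu .
\]
The standard error formula for Lipschitz semigroups \cite[Theorem 2.9]{Bressan} bounds the distance between a Lipschitz curve and the trajectory with the same initial value by $L$ times the time integral of the left-hand side. We use it on each step, and add the jumps of $W$ in time. This gives
\[
\sup_{0\le t\le T}\|W(t)-\cS_tU_0\|_{L^1}\le C\big(\cR+(1+T)\nu\big).
\]
By \eqref{change1}, \eqref{close} and \eqref{defect}, we obtain for small $\eps$
\[
\sup_{0\le t\le T}\int_\bbr\eta(U|\cS_tU_0)\,dx\le C\big(E_0+\sqrt{TE_0}\big)+C_0\sqrt\nu .
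\]
Letting $\eps\to0$, and then $\nu\to0$, proves \eqref{main-est}. \qed

\medskip
{\bf Proof of Theorem \ref{thm:gamma}.} For each integer $m$, we apply Proposition \ref{prop:approx} with $T=m$, and with $\nu\le1/m^2$ so small that the right-hand sides of \eqref{close} and \eqref{defect} are at most $1/m$. We take a sufficiently small $\eps_m$ in the given sequence, and denote the resulting function by $W^m$. Then $W^m(t)\in\cB_C$, and
\[
\|W^m(t)-W^m(t')\|_{L^1}\le C|t-t'|+C/m .
\]
By Helly's theorem, a subsequence converges in $L^1_{loc}(\bbr)$, locally uniformly in time. Its limit $U^*$ satisfies $U^*(t)\in\cB_C$ and $U^*(0)=U_0$.

A shock moving with the speed $\sigma_j$ satisfies \eqref{Euler} and the entropy inequality. Hence the errors of $W^m$ in these relations are measures of mass at most $C(\cR+T\nu)\le C/m$, and $U^*$ is an entropy solution. Finally, \eqref{change1} gives
\[
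\int_{-R}^R\eta(U^{\eps_m}|U^*)\,dx\le C\int_\bbr\eta(U^{\eps_m}|W^m)\,dx+C\int_{-R}^R|W^m-U^*|\,dx,
\]
which tends to zero locally uniformly in time. \qed

\begin{appendix}
\section{Global existence of the smooth solutions}\label{app}

For $\gamma>1$, the solutions used above are constructed in \cite{KV-global} under a one-sided condition on $\partial_xu_0$. For $\gamma=1$, see \cite{EEKO}. We include a short proof which needs no such condition. The bound on $h_x$ is the case $\alpha=\gamma$ of an argument of Burtea-Haspot \cite{BH}.

Fix $\eps>0$ and data as in \eqref{data}. By the standard local theory (see \cite{MV,CDNP,KV-global}), there is a unique solution on a maximal interval $[0,T^*)$, with $v$ bounded below on compact subintervals and
\[
(v-\bar v,\ u-\bar u)\in C([0,T^*);H^4(\bbr)).
\]
If $T^*<\infty$, then $v+1/v$ is unbounded on $[0,T^*)\times\bbr$. Assume that $T^*<\infty$. In what follows, $C$ may depend on $\eps$, $T^*$ and the data.

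Since $\eps h_t=u-h$, the function $\zeta:=\eps h_x-v$ satisfies $\eps\zeta_t=-\zeta-v$. Hence
\beq\label{hx}
\eps h_x=v+e^{-t/\eps}\zeta(0,x)-\frac1\eps\int_0^te^{-(t-t')/\eps}v(t',x)\,dt'\le v+C .
\eeq
At a spatial maximum of $v$ we have $p_{xx}\ge0$, and \eqref{NSh} gives $v_t\le h_x\le C(1+v)$. As $v\to v_\pm$ at infinity, it follows that $v\le C$. Then \eqref{hx} gives $|h_x|\le C$.

Next, $p_t=\gamma p^{1+1/\gamma}(\eps p_{xx}-h_x)$. At a spatial maximum of $p$, this yields $p_t\le C(1+\|p\|_{L^\infty}^2)$. The right-hand side is integrable on $(0,T^*)$ by \eqref{basic1} and \eqref{sup-p}, whose proofs apply on $[0,T^*)$. Thus $p$ is bounded as well. This contradiction shows that $T^*=\infty$.
\end{appendix}

\end{document}
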